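\documentclass[10pt,reqno]{amsart}

\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,mathtools}
\usepackage[letterpaper,textwidth=5.7in,textheight=8.55in,centering]{geometry}
\usepackage{enumitem}
\usepackage[colorlinks=true]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\one}{\mathbf 1}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\Tan}{\operatorname{Tan}}
\newcommand{\Rh}{R_{\mathrm{hid}}}
\newcommand{\Rv}{R_{\mathrm{vis}}}

\title[Discreteness of the full Dirichlet $p$-spectrum]
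{Discreteness of the full Dirichlet $p$-spectrum\\ on almost every Euclidean domain}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that, in every dimension $N\geq2$ and for every $p>N$, the full spectrum of the Dirichlet $p$-Laplacian is discrete on almost every smooth bounded domain in $\R^N$. On such a domain the eigenvalues form a sequence tending to infinity, each of them is simple and nondegenerate, and no eigenfunction vanishes on a set of positive measure. This gives a generic affirmative answer to Lindqvist's discreteness question, at a fixed exponent and at all energies. It is a continuum counterpart of Colbrook's finiteness theorem for graphs.

Only the boundary is perturbed. A transversality argument would therefore normally require unique continuation, which is open for $N\geq3$. We do not assume it. We show instead that the two configurations which could conceal part of an eigenfunction from the boundary, a separating wall of critical points and a region on which the eigenfunction vanishes, occur only for a null set of domains. The proof combines a Bochner inequality, a stability estimate for critical walls, Runge approximation, and a Sard lemma for continuous families of solutions.
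\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

On a bounded domain $\Omega\subset\R^N$, the spectral theorem arranges all Dirichlet eigenvalues of the Laplacian in a sequence tending to infinity. For the problem
\begin{equation}\label{eq:eigen}
 -\dv\bigl(|\nabla u|^{p-2}\nabla u\bigr)=\lambda|u|^{p-2}u
 \quad\hbox{in }\Omega,\qquad u\in W_0^{1,p}(\Omega)\setminus\{0\},
\end{equation}
with $p\ne2$, the Ljusternik--Schnirelmann construction still produces such a sequence. It says nothing about the other eigenvalues, which are now known to exist on suitable domains \cite{Bobkov,FBP}. We write $\sigma_p(\Omega)$ for the full spectrum, the set of all $\lambda$ for which \eqref{eq:eigen} has a weak solution.

Lindqvist asked whether $\sigma_p(\Omega)$ can be enumerated and whether it is discrete \cite[p.~194]{Lindqvist}. Discreteness at a fixed $p\neq2$ is singled out in \cite{FBP} as the main open problem of the subject. For $N\geq2$, the available positive results concern the first eigenvalue, or the eigenvalues below a fixed level when $p$ is close to $2$ in terms of that level \cite{FBPS}. Colbrook recently settled the corresponding problem for finite graphs by o-minimal geometry \cite{Colbrook}, a finite-dimensional method. Theorem~A proves discreteness for \eqref{eq:eigen} itself, for every $p>N$ and almost every smooth domain. Theorem~B supplies the compactness on which it rests.

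\subsection{Main results}

We first specify the meaning of ``almost every''. Let $\Omega_0\subset\R^N$ be bounded and connected with $C^\infty$ boundary and outer normal $n_0$. Choose $r_0>0$ so that $(x,r)\mapsto x+rn_0(x)$ embeds $\partial\Omega_0\times(-2r_0,2r_0)$. We call a sequence $(h_j)_{j\geq1}$ in $C^\infty(\partial\Omega_0)$ \emph{admissible} if
$$
 \sum_j\|h_j\|_\infty<r_0,\qquad \sum_j\|h_j\|_{C^k}<\infty\quad(k\geq1),
$$
and every non-empty open subset of $\partial\Omega_0$ contains the support of some $h_j\geq0$ with $h_j\not\equiv0$. Such sequences exist and can be arbitrarily small. Give $\Theta=[-1,1]^{\mathbb N}$ the product of the uniform probability measures. For $\theta\in\Theta$, set $h_\theta=\sum_j\theta_jh_j$, and let $\Omega_\theta$ be the deformation of $\Omega_0$ with boundary
$$
 \partial\Omega_\theta=\{x+h_\theta(x)n_0(x):x\in\partial\Omega_0\}.
$$

An eigenpair $(\lambda,u)$ is \emph{normalised} if $\|u\|_p=1$. Set $\Phi(\xi)=|\xi|^{p-2}\xi$ for scalars and vectors, and
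$$
 g=|\nabla u|,\qquad A=D\Phi(\nabla u),\qquad
 \cE(\varphi)=\int_\Omega g^{p-2}|\nabla\varphi|^2,\qquad
 \cM(\varphi)=\int_\Omega|u|^{p-2}\varphi^2.
$$
Let $\cH$ be the completion of $C_c^\infty(\Omega)$ for the seminorm $\|\varphi\|_{\cH}^2=\cE(\varphi)+\cM(\varphi)$, modulo its null space. The linearised operator $L:\cH\to\cH^*$ is defined by
$$
 \langle L\varphi,\psi\rangle=Q(\varphi,\psi)
 =\int_\Omega A\nabla\varphi\cdot\nabla\psi-(p-1)\lambda\int_\Omega|u|^{p-2}\varphi\psi.
$$
Homogeneity gives $Lu=0$. We call $u$ \emph{nondegenerate} if $\ker L=\R u$.

\begin{theorem}[Theorem A: discreteness on almost every domain]\label{thm:A}
Let $p>N\geq2$, and let $\Omega_0$ and $(h_j)$ be as above. For almost every $\theta\in\Theta$, the following hold on $\Omega=\Omega_\theta$.
\begin{enumerate}[label=\textup{(\roman*)}]
\item For every $\Lambda$, only finitely many normalised eigenpairs have $\lambda\leq\Lambda$. In particular, $\sigma_p(\Omega)$ is a sequence tending to infinity.
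\item Every eigenvalue is simple: its eigenfunctions are the nonzero multiples of one function.
\item Every eigenfunction is nondegenerate.
\item The zero set and the critical set of every eigenfunction $u$ have measure zero, and every connected component of $\{x\in\overline\Omega:\nabla u(x)\ne0\}$ meets $\partial\Omega$.
\end{enumerate}
\end{theorem}

The second result involves neither genericity nor boundary regularity. Let $m(u)$ be the supremum of the dimensions of the subspaces of $\cH$ on which $Q(\varphi,\varphi)\leq0$. This is the sum of the Morse index and the nullity of $u$.

\begin{theorem}[Theorem B: compactness and a Weyl bound for the Morse index]\label{thm:B}
Let $p>N\geq2$, and let $(\lambda,u)$ be an eigenpair on a bounded open set $\Omega$. The embedding $\cH\to L^2(\Omega,|u|^{p-2}dx)$ is compact, $L$ is Fredholm of index zero, and
$$
 m(u)\leq C(N,p)\,|\Omega|\,\lambda^{N/p}.
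$$
\end{theorem}

\subsection{Consequences and interpretation}

Theorem~A concerns all eigenvalues, whether or not they have a min--max description. It shows in particular that, for $p>N$, the spectrum typically has gaps at arbitrarily high energies.

\begin{corollary}[Density and the min--max sequence]\label{cor:dense}
Let $p>N\geq2$. Every smooth bounded domain in $\R^N$ is a $C^\infty$ limit of domains satisfying \textup{(i)--(iv)}. On these domains the Ljusternik--Schnirelmann eigenvalues are pairwise distinct, and each is isolated in the full spectrum.
\end{corollary}

Indeed, a set of full measure is dense in $\Theta$, and a repeated min--max value has infinitely many normalised eigenfunctions (see \cite[Section~1]{Bobkov}). Taking $\Omega_0$ to be a ball gives uniformly convex domains with discrete $p$-spectrum. We make no assertion about an individual domain, such as the ball itself, or about $p\leq N$.

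The restriction to perturbations of the domain is the main difficulty. A perturbation of a weight or a metric acts at every point where the eigenfunction is active. A perturbation of the boundary reaches the interior only through the linearised equation, and that equation degenerates on the critical set of $u$. Nothing known prevents this set from separating the domain. For radial eigenfunctions with several nodal domains it does so.

\subsection{Ideas of the proofs}

For Theorem~B, a Bochner identity controls $\varphi$ where $|\nabla u|\gtrsim|u|$. Its quadratic form is positive exactly when $p>N$. The eigen-equation controls $\varphi$ in the remaining region.

For Theorem~A, we do not construct a manifold of solutions. If a conclusion fails for a set of parameters of positive measure, we select one offending eigenpair for each parameter, continuously on a compact set of positive measure. Normalised differences within this family converge to solutions of the linearised problem. A Sard lemma shows that, at almost every parameter, the space of these limits is at least as large as the space of perturbations.

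This leaves two obstructions. Suppose first that a wall of critical points cuts off a region from the boundary. By the Pohozaev identity, part of the wall lies in $\{u\ne0\}$. There we prove that a persistent wall imposes infinitely many independent linear conditions on the limits, without any regularity theory for the wall. Theorem~B shows that only finitely many of these conditions can be redundant, so there are too few limits. Suppose next that $u$ vanishes on a set of positive measure. Runge approximation produces a boundary perturbation which preserves $\lambda$ and raises $u$ by at least a small multiple of $|u|$ around that set. A logarithmic estimate then shows that the zeros disappear, contradicting continuity of the family.

\subsection{Historical context and relation to earlier work}

The study of upper bounds for the set of critical levels goes back to Fu\v{c}\'ik, Ne\v{c}as, J.~Sou\v{c}ek and V.~Sou\v{c}ek \cite{FNSS}; their smoothness and Fredholm hypotheses fail for \eqref{eq:eigen}. An unbounded min--max sequence was constructed in \cite{GAP}, and Anane proved that the first eigenvalue is simple and isolated \cite{Anane}. Bobkov found eigenvalues outside the min--max sequence for $p>2$ near $2$ \cite{Bobkov}, and Fern\'andez Bonder and Pinasco found them for every $p\ne2$ \cite{FBP}.

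The closest earlier result is due to Fern\'andez Bonder, Pinasco and Salort \cite[Theorem~1.2]{FBPS}. If $\Omega$ is convex or of class $C^{1,\alpha}$, and the eigenvalues of the Laplacian below a non-eigenvalue $\Lambda$ are simple, they show that $\sigma_p(\Omega)\cap[0,\Lambda)$ is finite and simple for $|p-2|<\delta(\Lambda,\Omega)$. They inherit a quantitative unique continuation property from the case $p=2$. No such comparison is available for a fixed $p>N$. Unique continuation has recently been proved in the plane and for axially symmetric solutions, but remains open in general for $N\geq3$ \cite{Mercuri1,Mercuri2}. For $p=2$, generic simplicity under domain perturbation is due to Micheletti \cite{Micheletti} and Uhlenbeck \cite{Uhlenbeck}. For graphs, generic separation of critical values is proved in \cite{Colbrook}.

Several of our tools are adapted from the literature. Weighted compact embeddings and the linearisation of normalised differences were developed for positive solutions by Tak\'a\v{c} \cite{Takac}, Damascelli and Sciunzi \cite{DS}, and Brasco and Lindgren \cite{BL}. Lemma~\ref{lem:layer} is a version of estimates in \cite{DS}; related measure and stability estimates for the obstacle problem appear in \cite{LS}. The pointwise inequality \eqref{eq:bochner} is of the type found in \cite{DPZZ,Sarsa}, and $p>N$ is the condition for the weight $g^{p-4}$ to lie in Sarsa's range. Lemma~\ref{lem:rellich} localises the Pucci--Serrin identity \cite{DMS}. The duality proof of Runge approximation goes back to Lax \cite{Lax} and Malgrange, and Lemma~\ref{lem:sard} belongs to the classical theory of contingents \cite[Chapter~IX]{Saks}.

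\subsection{Organisation}

Section~\ref{sec:critical} collects estimates near the critical set, and Section~\ref{sec:compact} proves Theorem~B. Sections~\ref{sec:linear}--\ref{sec:sard} treat the linearisation, critical walls, and the Sard lemma. Section~\ref{sec:generic} proves Theorem~A.

\section{The critical set of an eigenfunction}\label{sec:critical}

From now on $p>N\geq2$, so $p>2$. For an eigenfunction $u$, set $q=\Phi(\nabla u)$ and $R=\{x\in\Omega:g(x)>0\}$. Fix a smooth nondecreasing $\eta$ with $\eta=0$ on $(-\infty,1/2]$ and $\eta=1$ on $[1,\infty]$, and set $\omega_\gamma=\eta(g/\gamma)$. We use $g^{p-2}I\leq A\leq(p-1)g^{p-2}I$ and the elementary inequalities
\begin{gather}
 \begin{aligned}
 (\Phi(\xi+h)-\Phi(\xi))\cdot h&\geq c(|\xi|^{p-2}+|h|^{p-2})|h|^2,\\
 |\Phi(\xi+h)-\Phi(\xi)|&\leq C(|\xi|^{p-2}+|h|^{p-2})|h|,
 \end{aligned}\label{eq:monotone}\\
 |\Phi(\xi+h)-\Phi(\xi)-D\Phi(\xi)h|\leq\varepsilon|\xi|^{p-2}|h|+C_\varepsilon|h|^{p-1}.\label{eq:taylor}
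\end{gather}
Besides linear Schauder theory and the maximum principle \cite{GT}, we need two known facts.

\begin{enumerate}[label=\textup{(F\arabic*)}]
\item\label{F1} Eigenfunctions belong to $C^{1,\alpha}_{\rm loc}(\Omega)$. If $\Omega$ is smooth, they belong to $C^{1,\alpha}(\overline\Omega)$, with $\alpha$ and the norm controlled by $N$, $p$, $\lambda$, $\|u\|_\infty$ and the $C^2$ character of $\Omega$ \cite{Lieberman}. Near a point where $\nabla u\ne0$, including such a point of a smooth boundary, Schauder theory gives $u\in C^3$.
\item\label{F2} Let $\mathsf A$ be symmetric, locally Lipschitz and positive definite, and let $V$ be locally bounded, on a connected open set. A solution of $\dv(\mathsf A\nabla\psi)+V\psi=0$ that vanishes on a non-empty open subset vanishes identically \cite{AKS}. By extension by zero, the same holds if $\psi=\partial_n\psi=0$ on a smooth piece of the boundary up to which the hypotheses hold.
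\end{enumerate}

\begin{lemma}[The critical layer]\label{lem:layer}
One has $\one_Rg^{p-2}|D^2u|^2\in L^1_{\rm loc}(\Omega)$. If $B$ is a ball with closure in $\{u\ne0\}$, then, for $\gamma>0$,
\begin{gather}
 \int_{B\cap\{0<g<\gamma\}}g^{p-2}|D^2u|^2\leq C\gamma,\qquad
 |B\cap\{g<\gamma\}|\leq C\gamma^{p-1},\label{eq:layer1}\\
 \int_Bg^{2-p}\leq C,\qquad\int_B|\nabla\omega_\gamma|\leq C,\qquad
 \int_{B\cap\{g>\gamma\}}g^{p-4}|D^2u|^2\leq\frac C\gamma.\label{eq:layer2}
\end{gather}
The constant is uniform when $\lambda$, $|u|$, $g$ and $(\lambda|u|^{p-1})^{-1}$ are bounded on a fixed larger ball.
\end{lemma}

\begin{proof}
In $R$, the derivative $u_k=\partial_ku$ solves $-\dv(A\nabla u_k)=(p-1)\lambda|u|^{p-2}u_k$. Let $0\leq\chi\in C_c^\infty(\Omega)$ and $T(t)=\operatorname{sgn}(t)\min\{(|t|-\delta)_+,\gamma\}$. The test function $\chi^2T(u_k)$ has compact support in $R$, and gives
$$
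 \int_{\{\delta<|u_k|<\delta+\gamma\}}\chi^2g^{p-2}|\nabla u_k|^2
 \leq C\int_R|T(u_k)|\bigl(\chi^2+\chi|\nabla\chi|g^{p-2}|\nabla u_k|\bigr).
$$
For $\gamma=\infty$, absorb the last term and let $\delta\downarrow0$ to obtain local integrability. For finite $\gamma$, the right side is then at most $C\gamma$. This proves the first estimate in \eqref{eq:layer1}.

Now support $\chi$ in a slightly larger ball on which $u$ has one sign, and test \eqref{eq:eigen} with $\chi^2(1-\omega_\gamma)^2$. For $I=\int\chi^2(1-\omega_\gamma)^2$, the first estimate gives
$$
 cI\leq C\gamma^{p-1}+C\gamma^{p-2}\int_{\{\gamma/2<g<\gamma\}}\chi^2(1-\omega_\gamma)|D^2u|
 \leq C\gamma^{p-1}+C\gamma^{(p-1)/2}I^{1/2}.
$$
This proves the second. Dyadic summation and the Cauchy--Schwarz inequality give \eqref{eq:layer2}.
\end{proof}

Thus $R$ and $\{u\ne0\}$ differ by a null set. An element of $\cH$ is therefore determined by its restriction to $R$, which lies in $H^1_{\rm loc}(R)$. H\"older's inequality shows that $W_0^{1,p}(\Omega)$ maps continuously into $\cH$.

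For the rest of this section, $\Omega$ is smooth, with outer normal $n$. Set $\widehat R=\{x\in\overline\Omega:g(x)>0\}$. Let $\Rv$ be the union of the components of $\widehat R$ that meet $\partial\Omega$, and let $\Rh=\widehat R\setminus\Rv$. We call the latter open set the \emph{hidden region}.

\begin{lemma}[A localised Rellich identity]\label{lem:rellich}
Let $S$ be the indicator of a union of components of $\widehat R$. For every smooth vector field $X$,
$$
 \int_\Omega S\bigl[g^p\dv X-p(DX\,q)\cdot\nabla u+\lambda X\cdot\nabla|u|^p\bigr]
 =-(p-1)\int_{\partial\Omega}Sg^p\,X\cdot n.
$$
\end{lemma}

\begin{proof}
In $R$, the bracket is the divergence of $P=g^pX-p(X\cdot\nabla u)q$. The field $S\omega_\gamma P$ is $C^1$, and Lemma~\ref{lem:layer} gives $\nabla\omega_\gamma\cdot P=O(\gamma^{p/2})$ in $L^1_{\rm loc}(\Omega)$. Hence $SP$, which is continuous on $\overline\Omega$, has the bounded distributional divergence $S\dv P$. Apply the divergence theorem, noting that $P\cdot n=(1-p)g^pX\cdot n$ on $\partial\Omega$.
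\end{proof}

\begin{lemma}[Location of a wall]\label{lem:wall-location}
If $\Rh\ne\varnothing$, then the support of the distribution $\nabla\one_{\Rh}$ meets $\{u\ne0\}$.
\end{lemma}

\begin{proof}
Otherwise $S=\one_{\Rh}$ is almost everywhere constant on each component of $\{u\ne0\}$. Then $\widetilde u=Su$ is a nonzero element of $W_0^{1,p}(\Omega)$ with $\nabla\widetilde u=S\nabla u$. Testing \eqref{eq:eigen} with $\widetilde u$ gives $\int|\nabla\widetilde u|^p=\lambda\int|\widetilde u|^p$. Lemma~\ref{lem:rellich} with $X(x)=x$ gives $(N-p)\int|\nabla\widetilde u|^p=N\lambda\int|\widetilde u|^p$. These identities are incompatible.
\end{proof}

\section{Compactness and the Morse index}\label{sec:compact}

Here $\Omega$ is any bounded open set. Until the end of the proof of Theorem~B we rescale so that $\lambda=1$. Constants depend only on $N$, $p$ and the indicated parameters.

\begin{lemma}[A weighted Hessian estimate]\label{lem:hessian}
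For $0<\kappa\leq1$ and $\varphi\in C_c^\infty(\Omega)$,
$$
 \int_{R\cap\{g\geq\kappa|u|\}}g^{p-4}|D^2u|^2\varphi^2\leq C_\kappa\|\varphi\|_{\cH}^2.
$$
\end{lemma}

\begin{proof}
In $R$, set $\nu=\nabla u/g$ and write $D^2u\,\nu=a\nu+\mathbf b$ with $\mathbf b\perp\nu$. Let $Z$ be the block of $D^2u$ on $\nu^\perp$, and let $\tau=\operatorname{tr}Z$. The equation reads $(p-1)a+\tau=-f$, where $f=\Phi(u)g^{2-p}$. Hence
\begin{equation}\label{eq:atau}
 -a\tau=\frac{\tau^2+\tau f}{p-1}\geq-Cf^2.
\end{equation}
The field $Y=D^2u\,\nabla u-\Delta u\,\nabla u=g(\mathbf b-\tau\nu)$ satisfies
$$
 \dv Y=|D^2u|^2-(\Delta u)^2,\qquad
 Y\cdot\nabla g=g(|\mathbf b|^2-a\tau),\qquad Y\cdot\nabla u=-g^2\tau.
$$
Consequently
\begin{equation}\label{eq:bochner}
\begin{aligned}
 \dv(g^{p-4}Y)
 &=g^{p-4}\Bigl[(p-2)|\mathbf b|^2+|Z|^2-\frac{\tau^2}{p-1}+\frac{p-2}{p-1}\tau f\Bigr]\\
 &\geq g^{p-4}\bigl(c|D^2u|^2-Cf^2\bigr).
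\end{aligned}
\end{equation}
The inequality uses $\tau^2\leq(N-1)|Z|^2$ and $p>N$.

Set $r=g/(\kappa|u|)$ and $\vartheta=\eta(r)$, a $C^1$ function on $R$. By \eqref{eq:atau},
\begin{align*}
 Y\cdot\nabla\omega_\delta&=\frac g\delta\,\eta'\Bigl(\frac g\delta\Bigr)(|\mathbf b|^2-a\tau)\geq-Cf^2,\\
 Y\cdot\nabla\vartheta&=r\eta'(r)\Bigl(|\mathbf b|^2-a\tau+\frac{g^2\tau}u\Bigr)
 \geq-C\Bigl(f^2+\frac{g^4}{u^2}\Bigr)\one_{\{1/2\leq r\leq1\}}.
\end{align*}
Where $r\geq1/2$ we have $g^{p-4}f^2\leq C_\kappa|u|^{p-2}$, and where $r\leq1$ we have $g^p/u^2\leq|u|^{p-2}$. Multiply \eqref{eq:bochner} by $\omega_\delta\vartheta\varphi^2$, which has compact support in $R$, and integrate by parts. This gives
$$
 c\int\omega_\delta\vartheta g^{p-4}|D^2u|^2\varphi^2
 \leq C_\kappa\cM(\varphi)+C\int\omega_\delta\vartheta g^{p-3}|D^2u||\varphi||\nabla\varphi|.
$$
Absorb the last term at the cost of $C\cE(\varphi)$, and let $\delta\downarrow0$.
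\end{proof}

\begin{lemma}[Transfer to the Laplacian]\label{lem:transfer}
For every $\varepsilon>0$ there is a linear map $T:\cH\to H_0^1(\Omega)$ such that
$$
 \|\nabla T\varphi\|_2^2\leq C_\varepsilon\|\varphi\|_{\cH}^2,\qquad
 \cM(\varphi)\leq\varepsilon\|\varphi\|_{\cH}^2+C_\varepsilon\|T\varphi\|_2^2.
$$
\end{lemma}

\begin{proof}
By density we may take $\varphi\in C_c^\infty(\Omega)$. Set $\rho=\eta(g/(2\kappa|u|))g^{(p-2)/2}$ on $R$ and $\rho=0$ elsewhere, and let $T\varphi=\rho\varphi$. The function $\rho$ is continuous on $\Omega$ and $C^1$ on $R$, where
$$
 |\nabla\rho|\leq C_\kappa\bigl(g^{(p-4)/2}|D^2u|+|u|^{(p-2)/2}\bigr)\one_{\{g\geq\kappa|u|\}}.
$$
Lemma~\ref{lem:hessian} bounds the Lipschitz functions $(\rho-\delta)_+\varphi$ in $H_0^1(\Omega)$. Letting $\delta\downarrow0$ gives the first estimate.

On $\{g\geq2\kappa|u|\}$ we have $\rho=g^{(p-2)/2}$, so this set contributes at most $C_\kappa\|T\varphi\|_2^2$ to $\cM(\varphi)$. For its complement, test \eqref{eq:eigen} with
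$$
 \eta\Bigl(\frac{|u|}\delta\Bigr)\Bigl[1-\eta\Bigl(\frac g{4\kappa|u|}\Bigr)\Bigr]\frac{\varphi^2}u
$$
and let $\delta\downarrow0$. With $C$ independent of $\kappa$, and all integrals taken over subsets of $\{u\ne0\}$,
\begin{align*}
 \int_{\{g\leq2\kappa|u|\}}|u|^{p-2}\varphi^2
 \leq{}&C\int_{\{g\leq4\kappa|u|\}}\Bigl(\frac{g^{p-1}}{|u|}|\varphi||\nabla\varphi|+\frac{g^p}{u^2}\varphi^2\Bigr)\\
 &+C\int_{\{2\kappa|u|\leq g\leq4\kappa|u|\}}\frac{g^{p-2}}{|u|}|D^2u|\varphi^2.
\end{align*}
The first term on the right is at most $C\kappa^{p/2}\|\varphi\|_{\cH}^2$. The second is at most $C_\kappa\|\varphi\|_{\cH}\|T\varphi\|_2$ by Lemma~\ref{lem:hessian}. Choose $\kappa$ small and apply Young's inequality.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
If $\varphi_k\rightharpoonup0$ in $\cH$, then $T\varphi_k\to0$ in $L^2$ by Rellich's theorem. Since $\varepsilon$ is arbitrary, $\cM(\varphi_k)\to0$. Thus the embedding is compact, and $L$ is a compact perturbation of a coercive operator.

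On a subspace where $Q(\varphi,\varphi)\leq0$, we have $\|\varphi\|_{\cH}^2\leq p\cM(\varphi)$. Take $\varepsilon=1/(2p)$. On this subspace $T$ is injective and $\|\nabla T\varphi\|_2^2\leq C\|T\varphi\|_2^2$. The $k$th Dirichlet eigenvalue of the Laplacian is at least $c_N(k/|\Omega|)^{2/N}$ \cite{LY}, so the dimension is at most $C|\Omega|$. Undoing the rescaling gives the factor $\lambda^{N/p}$.
\end{proof}

By compactness, the functions $|u|^{p-2}\varphi^2$ with $\|\varphi\|_{\cH}\leq1$ are uniformly integrable. Hence, for every $\varepsilon>0$, there is a finite union $K$ of closed balls in $R\cap\{u\ne0\}$ such that
\begin{equation}\label{eq:tail}
 |\{u\ne0\}\setminus K|\leq\varepsilon,\qquad
 \int_{\Omega\setminus K}|u|^{p-2}\varphi^2\leq\varepsilon\|\varphi\|_{\cH}^2\quad(\varphi\in\cH).
\end{equation}

\section{Linearisation under boundary perturbations}\label{sec:linear}

Extend eigenfunctions by zero. Let $\cZ\subset\Theta\times\R\times C_0(\R^N)$ be the set of triples $(\theta,\lambda,u)$ for which $(\lambda,u)$ is a normalised eigenpair on $\Omega_\theta$. By Morrey's inequality and \ref{F1}, each set $\cZ\cap\{\lambda\leq\Lambda\}$ is compact. Moreover, convergence in $\cZ$ implies $C^1$ convergence up to the boundary after pulling back by diffeomorphisms that converge smoothly to the identity.

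Fix $(\theta,\lambda,u)\in\cZ$ and write $\Omega=\Omega_\theta$. In the tubular coordinates $(x,r)$, set
$$
 X_j=h_j(x)\,\beta_j\bigl(r-h_\theta(x)\bigr)\,n_0(x),
$$
where $\beta_j$ is smooth, $\beta_j(0)=1$, and $\supp\beta_j$ lies within distance $\min\{\delta,\operatorname{diam}\supp h_j\}$ of zero. The small number $\delta>0$ is at our disposal, so the $X_j$ can be made to vanish on any prescribed compact subset of $\Omega$. Admissibility gives the following property.
\begin{enumerate}[label=\textup{(R)}]
\item\label{R} Every open set meeting $\partial\Omega$ contains the support of some $X_j$ such that $X_j\cdot n\geq0$ and $X_j\cdot n\not\equiv0$ on $\partial\Omega$.
\end{enumerate}

Let $J\subset\mathbb N$ be finite. For $s\in\R^J$, set $X_s=\sum_js_jX_j$ and $F_s=I+X_s$. When $s$ is small, $F_s$ maps $\Omega$ diffeomorphically onto $\Omega_{\theta+s}$. If $(\lambda',u')$ is an eigenpair there, then $v=u'\circ F_s$ satisfies
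\begin{equation}\label{eq:pullback}
 \int_\Omega\mathcal A_s(\nabla v)\cdot\nabla\zeta=\lambda'\int_\Omega\mathsf j_s\Phi(v)\zeta
 \qquad(\zeta\in W_0^{1,p}(\Omega)),
\end{equation}
where $\mathsf j_s=\det DF_s$ and $\mathcal A_s(\xi)=\mathsf j_s(DF_s)^{-1}\Phi((DF_s)^{-\mathsf T}\xi)$. Define
$$
 b_s(\zeta)=\frac d{d\tau}\Big|_{\tau=0}
 \int_\Omega\bigl[\mathcal A_{\tau s}(\nabla u)\cdot\nabla\zeta-\lambda\mathsf j_{\tau s}\Phi(u)\zeta\bigr],
$$
and write $b_j$ when $s$ is the $j$th coordinate vector. Since $|\mathcal A_s(\xi)-\Phi(\xi)|\leq C|s||\xi|^{p-1}$, we have $b_s\in\cH^*$. Lemma~\ref{lem:rellich} with $S=\one_{\widehat R}$ gives Hadamard's formula
\begin{equation}\label{eq:hadamard}
 b_s(u)=-(p-1)\int_{\partial\Omega}g^p\,X_s\cdot n.
\end{equation}
The formal tangent space to $\cZ$ in these directions is the finite-dimensional space
$$
 \cT_J=\Bigl\{(s,\mu,\varphi)\in\R^J\times\R\times\cH:
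 L\varphi+b_s=\mu\Phi(u),\ \ p\!\int\Phi(u)\varphi+\int|u|^p\dv X_s=0\Bigr\}.
$$
For its elements, $\varphi$ is $C^1$ on $\widehat R$, and pairing with $u$ gives $\mu=b_s(u)$.

\begin{proposition}[Limits of normalised differences]\label{prop:limits}
Let $(\theta+s_k,\lambda_k,u_k)\to(\theta,\lambda,u)$ in $\cZ$, with $s_k\in\R^J$ and no term equal to the limit. Let $O$ be the interior of $\Omega\cap\{u=0\}$, and assume that
\begin{equation}\label{eq:dead}
 |O\cap\{u_k\ne0\}|\rightarrow0.
\end{equation}
Set $v_k=u_k\circ F_{s_k}$, $w_k=v_k-u$, and
$$
 t_k^2=|s_k|^2+|\lambda_k-\lambda|^2+\|w_k\|_{\cH}^2+\|\nabla w_k\|_p^p.
$$
Along a subsequence, $t_k^{-1}(s_k,\lambda_k-\lambda,w_k)$ converges weakly to a nonzero element $(s,\mu,\varphi)$ of $\cT_J$, and $w_k/t_k\to\varphi$ in $C^1$ on compact subsets of $\widehat R$.
\end{proposition}

\begin{proof}
We have $0<t_k\to0$. Subtract the equations of $v_k$ and $u$ and test with $w_k$. By \eqref{eq:monotone}, the uniform $C^1$ bound and Young's inequality,
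\begin{equation}\label{eq:energy}
 t_k^2\leq C\bigl(|s_k|^2+|\lambda_k-\lambda|^2+\cM(w_k)+\|w_k\|_p^p\bigr).
\end{equation}
The functions $t_k^{-2/p}w_k$ are bounded in $W_0^{1,p}(\Omega)$, so a subsequence converges uniformly to a continuous function $W$. Since $\cM(t_k^{-2/p}w_k)\leq t_k^{2-4/p}\to0$, we have $W=0$ on $\{u\ne0\}$. By \eqref{eq:dead}, $w_k$ vanishes on each compact subset of $O$ outside a set of measure $o(1)$, so $W=0$ on $O$. These two open sets have dense union in $\Omega$. Hence $W=0$, that is, $\|w_k\|_p^p=o(t_k^2)$. Now \eqref{eq:energy} and Theorem~B show that a weak limit $(s,\mu,\varphi)$ is nonzero.

Since $\int(|\nabla w_k|^{p-1}+|w_k|^{p-1})\leq Ct_k^{2(p-1)/p}=o(t_k)$, inequality \eqref{eq:taylor} gives
$$
 \Phi(\nabla v_k)-q-A\nabla w_k=o(t_k),\qquad
 \Phi(v_k)-\Phi(u)-(p-1)|u|^{p-2}w_k=o(t_k)
$$
in $L^1(\Omega)$. We can therefore pass to the limit in \eqref{eq:pullback} for $\zeta\in C_c^\infty(\Omega)$, and in the identity $\int\mathsf j_{s_k}|v_k|^p=1$. Thus $(s,\mu,\varphi)\in\cT_J$.

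Near a compact subset of $\widehat R$, the functions $w_k/t_k$ are bounded in $H^1$ and vanish on $\partial\Omega$. They solve linear divergence-form equations that are uniformly elliptic, with uniformly H\"older coefficients and data. Schauder estimates bound them in $C^{1,\alpha}$, which proves the last assertion.
\end{proof}

\begin{lemma}[Determination from the boundary]\label{lem:boundary}
Let $U\subset\widehat R$ be relatively open, and suppose that each of its components meets $\partial\Omega$. Let $\psi\in\cH$ satisfy $L\psi=0$ in $U\cap\Omega$, and $b_j(\psi)=0$ whenever $\overline\Omega\cap\supp X_j\subset U$. Then $\psi=0$ in $U$.
\end{lemma}

\begin{proof}
By Schauder theory, $\psi$ is $C^2$ in $U$, and it vanishes on $U\cap\partial\Omega$. Let $j$ be as in the statement and set $\xi=X_j\cdot\nabla u$. On a compact subset of $\Omega$, the function $u\circ(I+\tau X_j)$ solves the pulled-back equation for small $\tau$. Differentiating gives $Q(\xi,\zeta)+b_j(\zeta)=0$ for $\zeta\in C_c^\infty(\Omega)$, where $Q$ is given by its integral formula. By density this holds for $\zeta=\psi$. Green's formula then yields
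$$
 0=b_j(\psi)=-(p-1)\int_{\partial\Omega}(X_j\cdot n)\,g^{p-2}\,\partial_nu\,\partial_n\psi.
$$
By \ref{R}, $\partial_n\psi=0$ on $U\cap\partial\Omega$. Apply \ref{F2} in each component of $U$.
\end{proof}

\begin{lemma}[Dimension count]\label{lem:count}
Let $l\geq0$, and let $\ell_1,\ldots,\ell_l\in\cH^*$ be linearly independent, with $\ell_i(u)=0$. Let $\mathcal K$ be the space of pairs $(\psi,\alpha)\in\cH\times\R^l$ such that
$$
 L\psi=\sum_i\alpha_i\ell_i,\qquad\int\Phi(u)\psi=0,\qquad b_j(\psi)=0\quad(j\in\mathbb N).
$$
For all sufficiently large finite $J$,
$$
 \dim\{(s,\mu,\varphi)\in\cT_J:\ell_1(\varphi)=\cdots=\ell_l(\varphi)=0\}=|J|-l+\dim\mathcal K.
$$
\end{lemma}

\begin{proof}
By Theorem~B, the displayed space is the kernel of a Fredholm map
$\R^J\times\R\times\cH\to\cH^*\times\R\times\R^l$ of index $|J|-l$. The annihilator of its range consists of the triples $(\psi,c,-\alpha)$ with
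$$
 L\psi+pc\,\Phi(u)=\sum_i\alpha_i\ell_i,\quad\int\Phi(u)\psi=0,\quad
 b_j(\psi)+c\int|u|^p\dv X_j=0\quad(j\in J).
$$
Pairing the first equation with $u$ gives $c=0$. These finite-dimensional spaces decrease as $J$ increases, so they eventually equal $\mathcal K$.
\end{proof}

\section{Stability of critical walls}\label{sec:walls}

If the critical set separates a ball, then $\nabla u$ can be switched off on one side and remains a gradient. The next result shows that this property passes to the limits in Proposition~\ref{prop:limits}. The difficulty is that the wall moves and has no known regularity.

\begin{proposition}[The linearised wall condition]\label{prop:wall}
Let $B_r$ be concentric balls of radius proportional to $r$, with $\overline B_4\subset\{u\ne0\}$. In Proposition~\ref{prop:limits}, suppose that $X_j=0$ on $B_4$ for $j\in J$. Let $S,S_k:B_4\to\{0,1\}$ be locally constant on $\{\nabla u\ne0\}$ and $\{\nabla u_k\ne0\}$, respectively, and assume that $S_k\to S$ in $L^1(B_4)$. Then, for every divergence-free $Y\in C_c^\infty(B_1;\R^N)$,
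$$
 \int S\nabla u\cdot Y=0,\qquad\int S\nabla\varphi\cdot Y=0.
$$
\end{proposition}

\begin{proof}
We may assume that $u>0$ on $\overline B_4$, where $v_k=u_k$. Write $g_k,q_k,\omega_{k,\gamma}$ for the quantities associated with $u_k$, and set $f=\lambda\Phi(u)$ and $f_k=\lambda_k\Phi(u_k)$. For large $k$ we have $f,f_k\geq c>0$, and Lemma~\ref{lem:layer} holds on $B_3$ with uniform constants. We abbreviate $t=t_k$ and $w=w_k$.

\emph{Step 1: primitives.} The function $S\omega_\gamma$ is $C^1$. By \eqref{eq:layer2}, $\nabla\omega_\gamma\wedge\nabla u$ and $\nabla\omega_\gamma\cdot q$ tend to zero in $L^1(B_3)$ as $\gamma\downarrow0$. Hence $S\nabla u$ is curl-free and $-\dv(Sq)=Sf$. The same holds for $u_k$. Thus there are Lipschitz functions $U,U_k$ on $B_3$ with
\begin{equation}\label{eq:primitives}
 \nabla U=S\nabla u,\quad-\dv\Phi(\nabla U)=Sf,\qquad
 \nabla U_k=S_k\nabla u_k,\quad-\dv\Phi(\nabla U_k)=S_kf_k.
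\end{equation}
This proves the first assertion.

\emph{Step 2: the volume between the walls.} Let $D=\{g>0,\ g_k>0,\ S\ne S_k\}$. It differs from $\{S\ne S_k\}$ by a null set. We claim that
\begin{equation}\label{eq:volume}
 |D\cap B_2|\leq C\epsilon,\qquad\epsilon=t^{(2p-2)/(2p-1)}.
\end{equation}
On $D$, set $\beta=\eta(g/g_k)$ and $P=(1-\beta)q+\beta q_k$. Then
$$
 |P|\leq C\min\{g,g_k\}^{p-1},\qquad-\dv P\geq c-|\nabla\beta||q-q_k|.
$$
Given $2\leq r<r'\leq3$, choose a cut-off $\chi$ equal to one on $B_r$ and supported in $B_{(r+r')/2}$, with $|\nabla\chi|\leq C/(r'-r)$. The function $\zeta=\chi\one_D\omega_\gamma\omega_{k,\gamma}$ is $C^1$ and has compact support in $D$. Therefore
$$
 c\int\zeta\leq\int|P||\nabla\zeta|+\int\zeta|\nabla\beta||q-q_k|.
$$
By \eqref{eq:layer2}, the derivatives of $\omega_\gamma$ and $\omega_{k,\gamma}$ contribute at most $C\gamma^{p-1}$. On the support of $\zeta\nabla\beta$, the numbers $g$ and $g_k$ are comparable and at least $\gamma/2$. The last integral is therefore at most
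$$
 C\int_{\supp(\zeta\nabla\beta)}g^{p-3}\bigl(|D^2u|+|D^2u_k|\bigr)|\nabla w|
 \leq C\gamma^{-1/2}\cE(w)^{1/2}\leq C\gamma^{-1/2}t.
$$

It remains to estimate the term containing $\nabla\chi$. Let $x\in D\cap\supp\chi$ and $\mathsf m=\min\{g(x),g_k(x)\}$. By H\"older continuity of the gradients, the ball of radius $c\,\mathsf m^{1/\alpha}(r'-r)$ about $x$ lies in $B_{r'}\cap\{g>0,\ g_k>0\}$, and hence in $D$. With $y(r)=|D\cap B_r|$ and $a=\alpha(p-1)/N$, this gives $\mathsf m^{p-1}\leq C(r'-r)^{-Na}y(r')^a$.

By \eqref{eq:layer1}, $y(r)\leq\int\zeta+C\gamma^{p-1}$. Choosing $\gamma=t^{2/(2p-1)}$, we obtain
$$
 y(r)\leq C\epsilon+C(r'-r)^{-1-Na}y(r')^{1+a}.
$$
Thus $y_i=y(2+2^{-i})$ satisfies $y_{i+1}\leq C\epsilon+C^{i+1}y_i^{1+a}$. If $y_{i+1}>2C\epsilon$ for every $i$, then $y_{i+1}\leq2C^{i+1}y_i^{1+a}$. Since $y_0\to0$ as $k\to\infty$, for large $k$ this forces $y_i\to0$, a contradiction. This proves \eqref{eq:volume}.

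\emph{Step 3: truncation.} The volume in \eqref{eq:volume} may exceed $t$, so a further gain is needed. Choose the additive constant so that $W=U_k-U$ has median zero on $B_1$. Let $\widetilde W$ be its truncation at the levels $\pm Mt$, where $M=\log(1/t)$. By \eqref{eq:layer2}, every measurable $E\subset B_3$ satisfies
\begin{equation}\label{eq:equi}
 \int_E|\nabla w|\leq t\Bigl(\int_Eg^{2-p}\Bigr)^{1/2}\leq Ct.
\end{equation}
Hence $S_kq_k-Sq$ and $S_kf_k-Sf$ are $O(\epsilon)$ in $L^1(B_2)$. Subtract the equations in \eqref{eq:primitives} and test with $\chi\widetilde W$, where now $\chi\in C_c^\infty(B_2)$ is nonnegative and equals one on $B_1$. By \eqref{eq:monotone}, $\int_{B_1}|\nabla\widetilde W|^p\leq CMt\epsilon$. H\"older's inequality and \eqref{eq:volume} give
$$
 \int_{D\cap B_1}|\nabla\widetilde W|\leq C(Mt)^{1/p}\epsilon=o(t),
$$
because $1/p>1/(2p-1)$.

Outside $D$ we have $\nabla\widetilde W=\one_{\{|W|<Mt\}}S\nabla w$ almost everywhere. Thus $\|\nabla\widetilde W\|_{L^1(B_1)}\leq Ct$, and Poincar\'e's inequality gives $|B_1\cap\{|W|\geq Mt\}|\leq C/M\to0$. By \eqref{eq:equi}, $\nabla\widetilde W-S\nabla w=o(t)$ in $L^1(B_1)$. Since $\int\nabla\widetilde W\cdot Y=0$, it follows that $\int S\nabla w\cdot Y=o(t)$. The functional $\varphi\mapsto\int S\nabla\varphi\cdot Y$ is bounded on $\cH$ by \eqref{eq:layer2}, so we may pass to the weak limit.
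\end{proof}

\section{A Sard lemma for continuous families}\label{sec:sard}

Let $\Xi\subset\Theta$ be compact, let $J$ be finite, and let $y:\Xi\to\R^d$ be continuous. For $\theta\in\Xi$, set $\Xi_\theta=\{s\in\R^J:\theta+s\in\Xi\}$. Let $\Tan(y,\theta)\subset\R^J\times\R^d$ be the linear span of all limits of unit vectors in the directions
$$
 \bigl(s,\ y(\theta+s)-y(\theta)\bigr),\qquad0\ne s\to0,\quad s\in\Xi_\theta.
$$

\begin{lemma}[Tangent directions at almost every parameter]\label{lem:sard}
For almost every $\theta\in\Xi$, the origin is a density point of $\Xi_\theta$, and the following hold.
\begin{enumerate}[label=\textup{(\roman*)}]
\item If $\dim\Tan(y,\theta)\leq|J|$, then $\Tan(y,\theta)$ projects onto $\R^J$.
\item Suppose that $d=1$ and $y(\theta+s)=y(\theta)+\ell(s)+o(|s|)$ on $\Xi_\theta$, with $\ell\ne0$ linear. Then each unit vector in $\ker\ell$ is a limit of $s_k/|s_k|$, where $0\ne s_k\to0$ in $\Xi_\theta$ and $y(\theta+s_k)=y(\theta)$.
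\end{enumerate}
\end{lemma}

\begin{proof}
The set of pairs consisting of a parameter and a limiting direction is Borel. It follows that the exceptional set is co-analytic in (i) and analytic in (ii), so both are measurable. By Fubini's theorem we may work on one slice, a compact set $E\subset\R^J$. The density assertion is then Lebesgue's theorem.

For (i), set $P(s)=(s,y(s))$, and suppose that the span at $s$ has dimension at most $|J|$. There is an orthogonal projection $\Pi$ of rank $|J|$, from a fixed countable dense family, such that
$$
 |P(s')-P(s)|\leq2|\Pi(P(s')-P(s))|
$$
for all $s'\in E$ near $s$. Such points $s$ are therefore covered by countably many compact sets $E_i\subset E$, on each of which this inequality holds for one $\Pi$ and all pairs. Thus $P(E_i)=\Gamma(A_i)$ for a compact set $A_i\subset\R^{|J|}$ and a Lipschitz map $\Gamma=(\Gamma_1,\Gamma_2)$, which we extend to $\R^{|J|}$. By Rademacher's theorem and the area formula \cite[3.1.6, 3.2.3]{Federer}, almost every $s\in E_i$ equals $\Gamma_1(a)$ for a density point $a$ of $A_i$ at which $\Gamma$ is differentiable and $D\Gamma_1(a)$ is invertible. The range of $D\Gamma(a)$ lies in the span at $s$ and projects onto $\R^J$.

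For (ii), the points at which $y$ is differentiable relative to $E$ are covered by countably many compact sets on which $y$ is Lipschitz. Up to a null set, they are therefore covered by compact sets $E_i\subset E$ on which $y$ agrees with a $C^1$ function $y_i$ \cite[3.1.16]{Federer}. At a density point of $E_i$ we have $\ell=Dy_i$. Where $Dy_i\ne0$, use $y_i$ as one of the coordinates. By Fubini's and Lebesgue's theorems, almost every such point is a density point of $E_i$ within its own level set of $y_i$. This gives (ii).
\end{proof}

\section{Eigenfunctions on almost every domain}\label{sec:generic}

One more estimate is needed. It is a strong comparison principle for solutions that are ordered with a margin proportional to $|u|$.

\begin{lemma}[Lifting of zeros]\label{lem:lift}
Let $u,v\in C^1(V)$ solve $-\dv\Phi(\nabla\,\cdot)=\lambda\Phi(\cdot)$ weakly in a connected open set $V$, with the same $\lambda>0$. If $v-u\geq\delta|u|$ for some $\delta>0$, then either $v>u$ in $V$ or $v\equiv u$.
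\end{lemma}

\begin{proof}
Set $w=v-u$ and $z=w+\varepsilon$. For $0\leq\chi\in C_c^\infty(V)$, let
$$
 I=\int\chi^pz^{-p}|\nabla w|^p,\qquad I'=\int\chi^pz^{-p}g^p.
$$
Constants below do not depend on $\varepsilon$. Test the difference of the equations with $\chi^pz^{1-p}$. Since $\Phi(v)\geq\Phi(u)$, inequalities \eqref{eq:monotone} and those of Young and H\"older give
$$
 I\leq C\int\bigl(g^{p-2}+|\nabla w|^{p-2}\bigr)z^{2-p}\chi^{p-2}|\nabla\chi|^2
 \leq C(I+I')^{(p-2)/p}.
$$
Next test the equation of $u$ with $\chi^pz^{-p}u$. Since $|u|\leq z/\delta$,
$$
 I'\leq C+C(I')^{(p-1)/p}\bigl(1+I^{1/p}\bigr).
$$
Hence $I'\leq C(1+I)$, and then $I\leq C$. By Morrey's inequality, $\log(w+\varepsilon)$ has locally bounded oscillation, uniformly in $\varepsilon$. The closed set $\{w=0\}$ is therefore open.
\end{proof}

A \emph{tame family} is a continuous map $\theta\mapsto(\theta,\lambda_\theta,u_\theta)\in\cZ$, defined on a compact set $\Xi\subset\Theta$ of positive measure, for which the indicators of $\{u_\theta\ne0\}$ and of $\Rh(u_\theta)$ depend continuously on $\theta$ in $L^1(\R^N)$.

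\begin{proposition}[Almost every member of a tame family is regular]\label{prop:tame}
For a tame family and almost every $\theta\in\Xi$, the eigenfunction $u=u_\theta$ has the following properties.
\begin{enumerate}[label=\textup{(\alph*)}]
\item Its hidden region is empty.
\item It is nondegenerate, and $\lambda_{\theta+s}=\lambda_\theta+b_s(u)+o(|s|)$ on $\Xi_\theta$ for every finite $J$.
\item Its zero set in $\Omega_\theta$ has measure zero.
\end{enumerate}
\end{proposition}

\begin{proof}
Apply Lemma~\ref{lem:sard} for every finite $J$, to $y(\theta)=\lambda_\theta$ and to every map $y(\theta)=(u_\theta(x_1),\ldots,u_\theta(x_d))$ with $x_i\in\mathbb Q^N$. Fix $\theta$ outside the countably many exceptional sets, and use the notation of Section~\ref{sec:linear}. Tameness implies \eqref{eq:dead} for every sequence $0\ne s_k\to0$ in $\Xi_\theta$. We call the limits that Proposition~\ref{prop:limits} associates with these sequences \emph{realised}.

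\emph{Step 1: a lower bound for the realised limits.} We claim the following.
\begin{equation}\label{eq:claim}
 \parbox{0.85\textwidth}{If a subspace $\mathcal V\subset\cT_J$ contains all realised limits and $\dim\mathcal V\leq|J|$, then $(s,\mu,\varphi)\mapsto s$ is an isomorphism of $\mathcal V$ onto $\R^J$.}
\end{equation}
An element of $\cT_J$ is zero if $s=0$ and $\varphi$ vanishes at all rational points of $R$. Since $\cT_J$ is finite-dimensional, there are rational $x_1,\ldots,x_d\in R$ for which
$$
 \Pi(s,\mu,\varphi)=\bigl(s,\ (\varphi(x_i)-X_s(x_i)\cdot\nabla u(x_i))_{i=1}^d\bigr)
$$
is injective on $\cT_J$. Let $y$ be the corresponding evaluation map. The local $C^1$ convergence in Proposition~\ref{prop:limits} gives
$$
 t_k^{-1}\bigl(s_k,\ y(\theta+s_k)-y(\theta)\bigr)\rightarrow\Pi(s,\mu,\varphi)\ne0.
$$
Hence $\Tan(y,\theta)\subset\Pi(\mathcal V)$, and Lemma~\ref{lem:sard}(i) proves \eqref{eq:claim}.

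\emph{Step 2: exclusion of the hidden region.} Suppose that $\Rh\ne\varnothing$, and set $S=\one_{\Rh}$. By Lemma~\ref{lem:wall-location}, there are balls as in Proposition~\ref{prop:wall} centred at a point of $\supp\nabla S$. Choose the fields $X_j$ to vanish on $B_4$.

The set $B_1\cap\supp\nabla S$ is infinite, since a finite set does not disconnect a ball. Take $l=m(u)+1$ disjoint small balls in $B_1$ centred at points of this set. In the $i$th ball, choose a compactly supported smooth divergence-free field $Y_i$ that equals a constant vector near the centre. The vector can be chosen so that the distribution $Y_i\cdot\nabla S$ is nonzero. The functionals
$$
 \ell_i(\varphi)=\int S\nabla\varphi\cdot Y_i
$$
are then linearly independent elements of $\cH^*$. By Proposition~\ref{prop:wall} and tameness, they annihilate $u$ and all realised limits.

Let $(\psi,\alpha)$ belong to the space $\mathcal K$ of Lemma~\ref{lem:count}. Since $S=0$ on $\Rv$, we have $L\psi=0$ in $\Rv\cap\Omega$, and Lemma~\ref{lem:boundary} gives $\psi=0$ on $\Rv$. The critical set in $B_1$ is null, so $S\nabla\psi=\nabla\psi$ almost everywhere there. By density of $C_c^\infty(\Omega)$ in $\cH$ and \eqref{eq:layer2},
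$$
 \ell_i(\psi)=\int\nabla\psi\cdot Y_i=0,\qquad\hbox{and hence}\qquad
 Q(\psi,\psi)=\sum_i\alpha_i\ell_i(\psi)=0.
$$
As $\psi$ determines $\alpha$, it follows that $\dim\mathcal K\leq m(u)<l$. For large $J$, Lemma~\ref{lem:count} places all realised limits in a space of dimension less than $|J|$. This contradicts \eqref{eq:claim} and proves (a).

\emph{Step 3: nondegeneracy.} Apply Lemma~\ref{lem:count} with $l=0$. Since $\Rv=\widehat R$, Lemma~\ref{lem:boundary} gives $\mathcal K=\{0\}$. Thus $\dim\cT_J=|J|$ for large $J$. By \eqref{eq:claim}, $\cT_J$ contains no nonzero element with $s=0$; the same then holds for every finite $J$. In particular, $\ker L=\R u$. Every realised limit has $s\ne0$ and $\mu=b_s(u)$, which gives the expansion in (b).

\emph{Step 4: a positive variation.} Suppose that the zero set of $u$ has positive measure. Choose $K$ as in \eqref{eq:tail}, with $\varepsilon$ small in terms of $N$, $p$ and $\lambda$. The form
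$$
 Q_K(\varphi)=Q(\varphi,\varphi)+p\lambda\int_K|u|^{p-2}\varphi^2
 \geq\bigl(\min\{1,\lambda\}-p\lambda\varepsilon\bigr)\|\varphi\|_{\cH}^2
$$
is coercive. Let $\varphi_*$ be the unique minimiser of $\frac12Q_K(\varphi)-\int_K\varphi$. Replacing $\varphi$ by $|\varphi|$ does not increase this functional, so $\varphi_*\geq0$, and
\begin{equation}\label{eq:phistar}
 L\varphi_*=\one_K\bigl(1-p\lambda|u|^{p-2}\varphi_*\bigr).
\end{equation}
Let $R'$ be the union of the components of $\widehat R$ that meet $K$, and let $\mathsf d$ be the distance to $\partial\Omega$. The strong maximum principle and Hopf's lemma give $\varphi_*\geq c\,\mathsf d$ on each compact subset of $R'$, for some $c>0$.

By (a), each ball of $K$ can be joined to $\partial\Omega$ within $R'$. We may therefore choose relatively open subsets $U_0\Subset U\Subset R'$ of $\overline\Omega$ such that $K\subset U_0$ and every component of $U_0$ meets $\partial\Omega$. Let $\Sigma$ be the relative boundary of $U$ in $\overline\Omega$, and let $\Sigma'\Subset R'\setminus\overline{U_0}$ be a relatively open neighbourhood of $\Sigma$. Set $J_0=\{j:\overline\Omega\cap\supp X_j\subset U_0\}$, an infinite set by \ref{R}. Let $\mathcal S$ be the space of pairs $(s,\varphi)$ with $s$ finitely supported in $J_0$ and $L\varphi+b_s=0$. By (b), such a $\varphi$ exists exactly when $b_s(u)=0$.

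We claim that these functions $\varphi$ approximate $\varphi_*$ in $L^2(\Sigma')$. Let $h\in L^2(\Sigma')$ be orthogonal to all of them. It defines an element of $\cH^*$ that annihilates $u$, so $h=L\psi$ for some $\psi\in\cH$. If $(s,\varphi)\in\mathcal S$, then $b_s(\psi)=-\int h\varphi=0$. Hence $s\mapsto b_s(\psi)$ is a multiple of $s\mapsto b_s(u)$ for $s$ supported in $J_0$. After subtracting a multiple of $u$ from $\psi$, we have $b_j(\psi)=0$ for all $j\in J_0$. Lemma~\ref{lem:boundary} gives $\psi=0$ on $U_0$, and \eqref{eq:phistar} gives $\int h\varphi_*=Q(\psi,\varphi_*)=0$. This proves the claim.

In $\Sigma'$, both $\varphi$ and $\varphi_*$ solve the homogeneous linearised equation and vanish on $\partial\Omega$. The approximation therefore holds in $C^1$ near $\Sigma$. Since $|u|\leq C\mathsf d$, after scaling we obtain $(s,\varphi)\in\mathcal S$ with
\begin{equation}\label{eq:margin}
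 \varphi\geq|u|+\mathsf d\qquad\hbox{on }\Sigma.
\end{equation}
We may assume $s\ne0$, by adding a small element of $\mathcal S$ and scaling again.

\emph{Step 5: exclusion of the zero set.} By \eqref{eq:hadamard} and \ref{R}, there is a finite $J\subset J_0$ containing the support of $s$ and an index $j$ with $b_j(u)\ne0$. Since $b_s(u)=0$, part (b) and Lemma~\ref{lem:sard}(ii) give $s_k\in\Xi_\theta$ and $\tau_k\downarrow0$ with
$$
 s_k/\tau_k\rightarrow s,\qquad\lambda_{\theta+s_k}=\lambda.
$$
Write $u_k=u_{\theta+s_k}$. For a suitable constant $c_0$, the unique element of $\cT_J$ above $s$ is $(s,0,\varphi+c_0u)$. By Proposition~\ref{prop:limits}, along a subsequence,
$$
 v:=\frac{u_k\circ F_{s_k}}{1+c_0\tau_k}=u+\tau_k\varphi+o(\tau_k)
 \qquad\hbox{in $C^1$ near }\Sigma.
$$
All these functions vanish on $\partial\Omega$. Thus \eqref{eq:margin} gives $v-u\geq\tau_k(|u|+\mathsf d/2)$ on $\Sigma$ for large $k$. Outside $U_0$, the map $F_{s_k}$ is the identity, so $v$ solves the same equation as $u$.

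Let $\zeta=((1\pm\tau_k)u-v)_+$ on $\Omega\setminus U$, and $\zeta=0$ on $U$. Then $\zeta\in W_0^{1,p}(\Omega)$. Testing the equations of $(1\pm\tau_k)u$ and $v$ with $\zeta$ gives
$$
 \cE(\zeta)+\|\nabla\zeta\|_p^p\leq C(p)\lambda\bigl(\cM(\zeta)+\|\zeta\|_p^p\bigr).
$$
Since $\zeta=0$ on $K$, \eqref{eq:tail} gives $\cM(\zeta)\leq2\varepsilon\cE(\zeta)$. The set $\{\zeta\ne0\}$ lies in $(\{u\ne0\}\cup\{u_k\ne0\})\setminus K$, which by tameness has measure at most $2\varepsilon$ for large $k$. Hence $\|\zeta\|_p^p\leq C(N,p)\varepsilon^{p/N}\|\nabla\zeta\|_p^p$. For our small $\varepsilon$ it follows that $\zeta=0$ for both choices of sign. In other words,
$$
 v-u\geq\tau_k|u|\qquad\hbox{in }\Omega\setminus U.
$$
Because $\Omega$ is connected, each component of $\Omega\setminus\overline U$ has a boundary point in $\Sigma\cap\Omega$, where $v>u$. Lemma~\ref{lem:lift} gives $v>u$ throughout $\Omega\setminus\overline U$. The zeros of $u$ in $\overline U\subset\widehat R$ form a null set. Thus $u_k\ne0$ at almost every zero of $u$ in $\Omega$, for all large $k$. This contradicts tameness and proves (c).
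\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
We first check measurability. By the $C^1$ convergence noted in Section~\ref{sec:linear}, each of the conditions $u(x)\ne0$, $x\in R$ and $x\in\Rv\cap\Omega_\theta$ defines an open subset of $\cZ\times\R^N$. Hence the indicators of $\{u\ne0\}$ and $\Rh$ are Borel maps from $\cZ$ to $L^1(\R^N)$. The triples with a non-empty hidden region, or with a zero set of positive measure, therefore form a Borel set. The eigenvalues of $Q$ relative to $\cM$ are given by the min--max principle over subspaces of $C_c^\infty(\Omega_\theta)$, so they are upper semicontinuous on $\cZ$. A triple is degenerate exactly when two of them vanish, which is also a Borel condition.

The projection to $\Theta$ of the union of these Borel sets is analytic, and hence measurable. Suppose that it has positive measure. The Jankov--von Neumann theorem \cite[Theorem~18.1]{Kechris} gives a measurable choice of an offending triple above each of its points. By Lusin's theorem, this choice restricts to a tame family, contradicting Proposition~\ref{prop:tame}. Together with Lemma~\ref{lem:layer}, this proves (iii) and (iv).

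Fix $\theta$ satisfying (iii) and (iv). If there were infinitely many normalised eigenpairs with $\lambda\leq\Lambda$, they would accumulate at one of them. Condition \eqref{eq:dead} holds because $O=\varnothing$. Proposition~\ref{prop:limits}, with $J=\varnothing$, then gives a nonzero pair $(\mu,\varphi)$ with $L\varphi=\mu\Phi(u)$ and $\int\Phi(u)\varphi=0$. Pairing with $u$ gives $\mu=0$, and nondegeneracy gives $\varphi=0$, a contradiction. The spectrum is unbounded by \cite{GAP}, so (i) follows.

Finally, the quadruples $(\theta,\lambda,u,\bar u)$ in which $u$ and $\bar u\ne\pm u$ are normalised eigenfunctions for the same $\lambda$ form a $\sigma$-compact set. Suppose that its projection has positive measure. Selection and Lusin's theorem give two tame families on one compact set $\Xi$, with the same eigenvalues. At almost every $\theta\in\Xi$, Proposition~\ref{prop:tame} applies to both, and the origin is a density point of every $\Xi_\theta$. The linear terms in (b) must then agree. By \eqref{eq:hadamard} and \ref{R}, $|\nabla u|=|\nabla\bar u|$ on $\partial\Omega$.

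Each component of $\widehat R(u)$ meets $\partial\Omega$. Near a point of this intersection, $\bar u$ has the same Cauchy data as $eu$ for some $e\in\{-1,1\}$. Near any point where $\nabla\bar u=e\nabla u\ne0$, the difference $\bar u-eu$ solves a linear equation to which \ref{F2} applies. By connectedness, $\bar u=eu$ on the whole component. Since $\widehat R(u)$ has full measure, $\bar u=eu$ and $\nabla\bar u=e\nabla u$ almost everywhere, with $e$ now a locally constant sign on $\widehat R(u)$. It follows that $A\nabla\bar u=(p-1)\Phi(\nabla\bar u)$ and $|u|^{p-2}\bar u=\Phi(\bar u)$. The equation of $\bar u$ therefore reads $L\bar u=0$. Nondegeneracy gives $\bar u=\pm u$, a contradiction. This proves (ii).
\end{proof}

\section{Consequences and open directions}

For $p>N$, a typical smooth domain has the same qualitative spectral structure as for the Laplacian: its eigenvalues are simple, isolated and tend to infinity. Theorem~A does not say that the min--max sequence lists all of them, and it gives no bound for their number. It also leaves the following questions open.

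\begin{enumerate}
\item Does Theorem~A hold for $1<p\leq N$, $p\ne2$? The hypothesis $p>N$ enters through \eqref{eq:bochner} and Morrey's inequality, and the linearisation uses $p>2$. For $2<p\leq N$, the first issue is whether the embedding in Theorem~B remains compact.
\item For fixed $\Lambda$, do the domains with finitely many eigenvalues below $\Lambda$ contain an open dense set? Our linearisation is taken at a fixed eigenpair, so it yields full measure and density but not openness.
\item How fast does the full counting function grow? Theorem~B bounds the Morse indices below $\Lambda$ by $C|\Omega|\Lambda^{N/p}$. The exponential spectral growth of graphs \cite{Colbrook} suggests that the number of eigenvalues may be exponential in this quantity.
\end{enumerate}

\end{document}
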